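# Mordell's conjecture for varieties with ample cotangent bundles in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a function field of characteristic zero, a smooth projective variety with ample cotangent bundle and Zariski dense rational points is isotrivial. In characteristic $p$ this is known for curves, and when $p$ is large in terms of the variety. We show that it is false for every $p$ and in every dimension $n\ge 2$, even when the Kodaira–Spencer map is non-zero. We also prove a height inequality $h_L(P)\le A\cdot d(P)+O(1)$ for algebraic points on varieties with ample cotangent bundles in characteristic $p$, and determine its exceptional set exactly.

## 0. Introduction

We fix an algebraically closed field $k$ of characteristic $p>0$ and a smooth projective curve $C$ over $k$. Put $F=k(C)$, and write $F^s\subset\bar F$ for its separable and algebraic closures. Varieties are geometrically integral.

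Let $X$ be an $n$-dimensional smooth projective variety over $F$ with $\Omega^1_{X/F}$ ample. We call $X$ *isotrivial* if $X_{\bar F}\simeq X_0\otimes_k\bar F$ for some variety $X_0$ over $k$. The higher dimensional Mordell conjecture for $X$ is the following assertion.

> **(M)** If $X(F)$ is Zariski dense in $X$, then $X$ is isotrivial.

Including its analogue in characteristic zero, it is known in these cases.

| Authors | Dimension | Characteristic |
|---|---|---|
| Manin [Ma], Grauert [Gr] | $n=1$ | $0$ |
| Samuel [Sa] | $n=1$ | $p>0$ |
| Noguchi [No], Martin-Deschamps [MD] | any | $0$ |
| Gillet and Rössler [GR] | any | $p>n^2\,c_1(\Omega^1_{X/F})^n$ |

For arbitrary $p$, Gillet and Rössler prove that if $X(F)$ is dense, then $X_{\bar F}$ is the image of a constant variety under a finite morphism. This leaves (M) open. Statements of this kind can fail for varieties which are merely of general type (see [Ga]). Our main theorem shows that an ample cotangent bundle does not save them.

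**Theorem A.** *For every $p$ and every $n\ge2$, there is a smooth projective morphism $f:\mathcal X\to\mathbb P^1_k$ with connected $n$-dimensional fibers such that:*

1. *every geometric fiber has ample cotangent bundle;*
2. *the Kodaira–Spencer map is non-zero at every point of $\mathbb P^1(k)$;*
3. *every point of $\mathcal X(k)$ lies on a section of $f$.*

*The generic fiber of $f$ is a counterexample to* (M).

Next we consider algebraic points. For $P\in X(\bar F)$, let $C_P$ be the smooth projective curve with function field $F(P)$. Given a line bundle $L$ on $X$, choose a projective model $(\mathcal X,\mathcal L)$ of $(X,L)$ over $C$. Let $\iota_P:C_P\to\mathcal X$ be the induced morphism, and put
$$
h_L(P)=\frac{\deg\iota_P^*\mathcal L}{[F(P):F]},\qquad
d(P)=\frac{2g(C_P)-2}{[F(P):F]}.
$$
Another model changes $h_L$ by a bounded function.

In characteristic zero, Moriwaki [Mo] proved that $h_L\le A\cdot d+O(1)$ outside a proper closed set if the Kodaira–Spencer map is non-zero. For curves in characteristic $p$, see [Sz] and [Ki].

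We say that a closed subvariety $V\subset X_{\bar F}$ is *of constant type* if $\dim V>0$ and there is a finite surjective morphism $Y\otimes_k\bar F\to V$ with $Y$ a projective variety over $k$.

**Theorem B.** *Let $X$ be a smooth projective variety over $F$ with $\Omega^1_{X/F}$ ample, and let $L$ be a line bundle on $X$. Let $Z\subset X_{\bar F}$ be the union of all subvarieties of constant type.*

1. *$Z$ is closed, and its irreducible components are of constant type.*
2. *There is a constant $A>0$ such that*
$$h_L(P)\le A\cdot d(P)+O(1)\qquad\text{for all }P\in X(\bar F)\setminus Z.$$
3. *If $L$ is ample, no such inequality holds on a non-empty open subset of a subvariety of constant type.*

For the varieties constructed in Theorem A we have $Z=X_{\bar F}$. So the Kodaira–Spencer criterion for a height inequality also fails in characteristic $p$.

In §1 we construct varieties whose cotangent bundle is a sum of copies of one ample line bundle. In §2 we study torsors under duals of ample bundles, and heights of jets. Both theorems are proved in §3. For Theorem A we divide a variety of §1 by a moving line of vector fields, as Moret-Bailly [MB] did for supersingular abelian surfaces. For Theorem B we use the tower of jet schemes as in [GR], together with an estimate at wildly ramified places.

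## 1. Varieties with split cotangent bundles

We write $\mathrm{Fr}$ for the absolute Frobenius morphism. Let $q=p^e$ and $\sigma=\mathrm{Fr}^e$. For a vector bundle $M$, the bundle $\sigma^*M$ has a canonical connection $\nabla$ for which the sections $\sigma^*m$ are horizontal.

Let $S$ be an $n$-dimensional smooth variety over $k$. Consider a vector bundle $M$ of rank $n+1$ on $S$ and an exact sequence
$$
0\to K\to\sigma^*M\xrightarrow{\ \phi\ }M\to\omega\to0
$$
in which $\omega$, and hence $K$, is a line bundle. Put $N=\operatorname{Im}\phi$. We call $(M,\phi)$ *versal* if $\nabla$ induces an isomorphism
$$
T_S\xrightarrow{\ \sim\ }\mathcal Hom(K,\sigma^*M/K). \tag{1.0}
$$

Let $\Delta=\operatorname{Spec}k[\varepsilon]/(\varepsilon^2)$. Since $\mathrm{Fr}$ on $\Delta$ factors through $\operatorname{Spec}k$, every Frobenius pull-back on $\Delta$ is canonically constant. Both sides of (1.0) have rank $n$. Thus versality means that a tangent vector $\Delta\to S$ along which the line $K\subset\sigma^*M$ is constant must be zero.

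**Proposition 1.1.** *For every $n\ge1$, there are a power $q$ of $p$, an $n$-dimensional smooth projective variety $S$ over $k$, and a versal pair $(M,\phi)$ on $S$ with $\omega$ ample.*

*Proof.* We use $\mathcal D$-elliptic sheaves. Let $B=\mathbb P^1_{\mathbb F_p}$ and $r=n+1$. Take a central division algebra of dimension $r^2$ over $\mathbb F_p(B)$ which splits at $\infty$, and a maximal order $\mathcal D$ in it. Let $I\subset B$ be a sufficiently large finite closed subscheme avoiding $\infty$ and the ramified places. Let $U$ be the complement of $I$, $\infty$ and the ramified places.

For a scheme $z:T\to U$, a prime denotes pull-back by $\mathrm{id}\times\mathrm{Fr}$ on $B\times T$. A *$\mathcal D$-elliptic sheaf* over $T$ consists of vector bundles $\mathcal E_i$ $(i\in\mathbb Z)$ of rank $r^2$ on $B\times T$ with right $\mathcal D$-actions, and $\mathcal D$-linear injections
$$
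j:\mathcal E_i\to\mathcal E_{i+1},\qquad \tau:\mathcal E_i'\to\mathcal E_{i+1},\qquad j\tau=\tau j'.
$$
One requires that $j^r$ identify $\mathcal E_{i+r}$ with $\mathcal E_i(\infty\times T)$. The cokernels of $j$ and $\tau$ must be vector bundles of rank $r$ on $\infty\times T$ and on the graph of $z$, respectively. A *level structure* is a $\mathcal D$-linear trivialization $\iota$ over $I\times T$ with $\tau\iota'=\iota$. We need two known results.

**(a)** [LRS, §§4–6] These objects, with level structure and up to a shift of the index, have a fine moduli scheme. It is smooth and projective over $U$, of relative dimension $r-1$.

**(b)** Over a completed algebraic closure of $\mathbb F_p(B)_\infty$, the generic fiber of this scheme is a finite disjoint union of quotients of Drinfeld's symmetric space by torsion-free cocompact lattices [BS]. Such quotients have ample canonical bundles [Mu].

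Ampleness is an open condition, so the fiber over some closed point $o\in U$ has ample canonical bundle. Let $q=p^e$ be the cardinality of its residue field. Choose $z\in U(k)$ over $o$, and let $S$ be a connected component of the fiber at $z$.

The scheme $o\times S$ is a disjoint union of $e$ copies of $S$, and $\mathcal D|_o$ is a matrix algebra. By Morita equivalence, the restriction of the universal $\mathcal E_0$ gives bundles $M_a$ $(a\in\mathbb Z/e)$ of rank $r$ on $S$. We number them so that $M=M_0$ belongs to the graph of $z$ and $j^{-1}\tau$ induces maps $\mathrm{Fr}^*M_{a-1}\to M_a$. These maps are isomorphisms for $a\ne0$. For $a=0$ the cokernel is a line bundle. Their composite defines
$$
\phi:\sigma^*M\simeq\mathrm{Fr}^*M_{e-1}\to M.
$$
The isomorphism here is itself a Frobenius pull-back, so it is horizontal.

We check versality. Let $\Delta\to S$ be a tangent vector along which $K$ is constant, and let $\Gamma\subset B\times\Delta$ be the graph of $z$. The data $\mathcal E_i',j',\iota'$ are constant over $\Delta$. By means of $\tau$, the sheaf $\mathcal E_{i+1}(-\Gamma)$ is the inverse image in $\mathcal E'_i$ of
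$$
\operatorname{Ker}(\tau|_\Gamma)=K^{\oplus r}\subset\mathcal E_i'|_\Gamma .
$$
Hence $\mathcal E_{i+1}$ and $\tau$ are constant. The relations $j\tau=\tau j'$ and $\iota=\tau\iota'$ show that $j$ and $\iota$ are constant too. So the tangent vector is zero.

It remains to see that $\omega$ is ample. The numerical class $c$ of $\det\mathcal E_0$ on $\{b\}\times S$ does not depend on $b\in B(k)$, and the corresponding class of $\det\mathcal E_0'$ is $pc$. For $b\neq z,\infty$, both $j$ and $\tau$ are isomorphisms on $\{b\}\times S$. Thus $c=pc$, so $c=0$. Taking $b=z$, we get $\det M\equiv0$. Therefore $K\equiv\omega$ and $\det N\equiv\omega^{-1}$. Now (1.0) gives $\det\Omega^1_S\equiv\omega^{n+1}$, and $\omega$ is ample. ∎

The cover in the next proposition is an Igusa variety. Its smoothness is in the spirit of Drinfeld's level structures [Dr]; compare [KM, Chapter 12] for modular curves and [Mt] for unitary Shimura varieties. What we need is the form of its coordinate changes.

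**Proposition 1.2.** *For every $n\ge1$, there is an $n$-dimensional smooth projective variety $Y$ over $k$ with an open covering by étale coordinate systems $(x_1,\dots,x_n)$ having the following properties.*

1. *Any two systems are related by*
$$x_i'=\alpha^px_i+\beta_i^p\qquad(1\le i\le n),\tag{1.2.1}$$
*where $\alpha$ is a unit independent of $i$ and the $\beta_i$ are regular functions.*
2. *The line bundle $\Lambda$ generated locally by $dx_1$ is ample.*

*In particular, $\Omega^1_Y\simeq\Lambda^{\oplus n}$.*

*Proof.* Take $S$, $M$ and $\phi$ as in Proposition 1.1. Inside the total spaces of $N^\vee$ and $(\sigma^*M)^\vee$, define
$$
H=\{v\mid v\circ\phi=\sigma^*v\ \text{ on }\sigma^*N\},\qquad
G=\{w\mid w\circ\sigma^*\phi=\sigma^*w\}.
$$
In local linear coordinates $\xi_1,\dots,\xi_n$, the equations of $H$ have the form $\xi_i^q=\sum_j a_{ij}\xi_j$. So $H$ is a scheme of $\mathbb F_q$-vector spaces, locally free of rank $q^n$ over $S$. A basis of its coordinate ring is given by the monomials with all exponents less than $q$.

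Similarly, $G$ is a finite group scheme over $S$. Its fibers have one-dimensional tangent spaces, because $\phi$ has corank one. Since $\phi$ maps $\sigma^*M$ onto $N$, the map $v\mapsto v\circ\phi$ is a closed immersion of $N^\vee$ into $(\sigma^*M)^\vee$. It carries $H$ into $G$, for
$$
v\circ\phi\circ\sigma^*\phi=\sigma^*v\circ\sigma^*\phi=\sigma^*(v\circ\phi).
$$

The scheme $H$ is étale over the open set $S^\circ$ where $K\not\subset\sigma^*N$. This set is non-empty: $\sigma^*N$ is stable under $\nabla$, so otherwise (1.0) would not be surjective. Take a connected component of the scheme of $\mathbb F_q$-bases of $H|_{S^\circ}$, and let $Y$ be its reduced closure in $H\times_S\dots\times_SH$. Then $Y$ is a projective variety, and $\pi:Y\to S$ is finite and surjective. Let $v_1,\dots,v_n\in H(Y)$ be the tautological points and put $w_i=v_i\circ\phi$.

For a local section $m_0$ of $M$ which generates $\omega$, we set
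$$x_i=w_i(\sigma^*m_0).$$
Replacing $m_0$ by $am_0+m$, with $a$ a unit and $m\in N$, changes $x_i$ into $a^qx_i+v_i(m)^q$. This has the form (1.2.1). It also shows that each $dx_i$ defines a global homomorphism $\pi^*\omega^q\to\Omega^1_Y$.

We claim that $dx_1,\dots,dx_n$ generate $\Omega^1_Y$. Let $\Delta\to Y$ be a tangent vector killed by all the $dx_i$. We mark objects over the closed point of $\Delta$ by a subscript $0$. Complete $m_0$ to a local basis of $M$ by a basis $m_1,\dots,m_n$ of $N$. Over $\Delta$ we have
$$\sigma^*M=V\otimes_kk[\varepsilon],$$
where $V$ is spanned by the $\sigma^*m_j$. The values of $w_i$ on this basis are $x_i$ and the $v_i(m_j)^q$ $(j\geq1)$, which all lie in $k$. So $w_i\in V^\vee$. The matrix of $\sigma^*\phi$ also has entries in $k$, so $G_\Delta=G_0\times\Delta$ inside $V^\vee\times\Delta$.

A general linear function $\ell\in V$ embeds $G_0$ in $\mathbb A^1$. It therefore embeds $H_\Delta$ in $\mathbb A^1_\Delta$, as the zero scheme of the characteristic polynomial of $\ell$ on $\mathcal O(H_\Delta)$. This polynomial is
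$$
\prod_{a\in\mathbb F_q^n}\Bigl(T-\ell\bigl(\textstyle\sum_i a_iw_i\bigr)\Bigr).\tag{1.2.2}
$$
Indeed, extend $\ell$ to a local section of $\sigma^*M$. The formula holds over $\pi^{-1}(S^\circ)$, where $H$ is the disjoint union of the sections $\sum a_iv_i$. Since $Y$ is integral, it holds on a whole neighborhood of our point.

The coefficients of (1.2.2) lie in $k$. Hence $H_\Delta=H_0\times\Delta$ inside $V^\vee\times\Delta$. On the other hand, the linear functions vanishing on $H_\Delta$ form exactly the line $K_\Delta$, because $\xi_1,\dots,\xi_n$ belong to the monomial basis of $\mathcal O(H_\Delta)$. So $K_\Delta$ is constant. By versality, the tangent vector is tangent to a fiber of $\pi$. That fiber is embedded in $(V^\vee)^n$ by the $w_i$, which are constant along $\Delta$. Thus the tangent vector is zero, and the claim follows.

Since $\dim Y=n$, the claim shows that $Y$ is smooth with étale coordinates $x_1,\dots,x_n$. Finally, $\Lambda\simeq\pi^*\omega^q$ is ample because $\pi$ is finite. ∎

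## 2. Ample vector bundles and jets

In the first two lemmas, $V$ is a projective variety of positive dimension over an algebraically closed field of characteristic $p$, and $E$ is an ample vector bundle on $V$. The first lemma is a form of the argument of [MD, §1] and [Mo, Proposition 2.3].

**Lemma 2.1.** *Let $W$ be a closed subvariety of a torsor under $E^\vee$ over $V$. Then either $W$ is finite over $V$, or $W$ carries $\dim W$ algebraically independent regular functions.*

*Proof.* The torsor is $\mathbb P(E')\setminus D$, where $0\to\mathcal O\to E'\to E\to0$ is the corresponding extension and $D=\mathbb P(E)$. The line bundle $\mathcal O(D)|_D=\mathcal O_{\mathbb P(E)}(1)$ is ample.

If the closure $\overline W$ misses $D$, then $W$ is proper and affine over $V$, hence finite. Otherwise $D|_{\overline W}$ is nef, and its top self-intersection is the degree of $D\cap\overline W$ with respect to an ample line bundle. So $D|_{\overline W}$ is big. The sections of its multiples are regular functions on $W$, and the lemma follows. ∎

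**Lemma 2.2** (cf. [GR, §2.2]).

1. *For every finite surjective morphism of varieties $V'\to V$, we have $H^0(V',E^\vee)=0$.*
2. *There is a finite surjective morphism of varieties $Y\to V$ such that $H^1(Y,E^\vee)\to H^1(Y',E^\vee)$ is injective for every finite surjective morphism of varieties $Y'\to Y$.*

*Proof.* A non-zero section in (1) would give a non-zero map $E\to\mathcal O$ on some curve, which contradicts ampleness.

For (2), we may assume that $V$ is normal. Then $\mathcal B=\mathrm{Fr}_*\mathcal O_V/\mathcal O_V$ is torsion-free, so it embeds in a sum of copies of an ample line bundle $R$. Choose $\epsilon>0$ such that $\mathcal O_{\mathbb P(E)}(1)-\epsilon R$ is nef. On a smooth curve mapping to $V$, every quotient line bundle of $(\mathrm{Fr}^i)^*E$ has degree at least $\epsilon p^i\deg R$. Hence
$$H^0(V,(\mathrm{Fr}^i)^*E^\vee\otimes\mathcal B)=0\qquad\text{if }\epsilon p^i>1.$$
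For these $i$, Frobenius pull-back is injective on $H^1(V,(\mathrm{Fr}^i)^*E^\vee)$.

Let $V^{1/p^i}$ be the normalization of $V$ in the field of $p^i$-th roots of its function field. Put $Y=V^{1/p^{i}}$ for a fixed $i$ with $\epsilon p^i>1$. We have proved (2) for $Y'=V^{1/p^l}$ with $l\ge i$. In general, after enlarging $Y'$, we may assume that it is normal and Galois over such a $V^{1/p^l}$. A section of a torsor over $Y'$ is unique by (1). It is therefore Galois invariant and descends to $V^{1/p^l}$. ∎

From now on, $X$ is as in Theorem B. Choose $t\in F$ with $F/k(t)$ finite and separable. There is a unique $k$-algebra homomorphism
$$
\delta=\sum_{j\ge0}\delta_js^j:F^s\to F^s[[s]],\qquad \delta_0=\mathrm{id},\quad\delta(t)=t+s.
$$
For a closed subscheme $V\subset X_{F^s}$, the *jet scheme* $J_m(V)$ over $\bar F$ is defined by
$$J_m(V)(R)=V\bigl(R[s]/(s^{m+1})\bigr),$$
where $R[s]/(s^{m+1})$ is an $F^s$-algebra through $\delta$. It is a closed subscheme of $J_m=J_m(X_{F^s})$.

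We have $J_0=X_{\bar F}$. By smoothness, $J_m\to J_{m-1}$ is a torsor under the pull-back of $T_{X/F}$. Applying $\delta$ to the coordinates of a point $P\in V(F^s)$ gives its jet $j_mP\in J_m(V)$.

Let $h$ denote the Weil height on $\bar F$, normalized relative to $F$. Note that $d(P)+3\ge1$ for all $P$.

**Proposition 2.3.** *Let $g$ be a regular function on a closed subvariety $W\subset J_m$. There is a constant $A$ such that*
$$h(g(j_mP))\le A\,(d(P)+3)$$
*for all $P\in X(F^s)$ with $j_mP\in W$.*

*Proof.* For $w\in C_P$, let $r_w$ be the exponent of the different of $t:C_P\to\mathbb P^1$. We first show that
$$
\operatorname{ord}_w\delta_j(y)\ge-2j\,r_w\qquad\text{for all }y\in\mathcal O_{C_P,w}.\tag{2.3.1}
$$
Write $\widehat{\mathcal O}=k[[u]]$ for the completed local ring. Let $\theta$ be $t$ or $1/t$, chosen to be regular at $w$. In both cases $\delta(\theta)-\theta\in s\widehat{\mathcal O}[[s]]$. Expand
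$$
\theta(u+v)=\theta(u)+cv+\sum_{i\ge2}c_iv^i,\qquad \operatorname{ord}_wc=r_w,\quad c_i\in\widehat{\mathcal O}.
$$
After the substitutions $s=c^2s_1$ and $v=cv_1$, the equation $\theta(u+v)=\delta(\theta)$ becomes
$$
v_1+\sum_{i\ge2}c_ic^{i-2}v_1^i=c^{-2}(\delta(\theta)-\theta)\in s_1\widehat{\mathcal O}[[s_1]].
$$
It has a solution $v_1\in s_1\widehat{\mathcal O}[[s_1]]$. The homomorphism $y\mapsto y(u+v)$ is the identity modulo $s$ and agrees with $\delta$ on $\theta$. By separability it equals $\delta$. Thus $\delta(y)\in\widehat{\mathcal O}[[s/c^2]]$, which is (2.3.1).

Embed $X$ in a projective space. Over a standard affine chart with coordinates $y_i$, the scheme $J_m$ is affine. Its coordinate ring is generated by functions whose values at $j_mP$ are the $\delta_j(y_i(P))$ with $j\le m$. On each chart, express $g$ as a polynomial in these functions, and let $l$ bound the degrees of these polynomials.

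At each place, $P$ has integral coordinates in one of the charts. By (2.3.1), the pole of $g(j_mP)$ at that place is at most $2ml\,r_w$ plus the largest pole of the finitely many coefficients. Summing over the places and using Hurwitz's formula, we get
$$
h(g(j_mP))\le\frac{2ml\sum_w r_w}{[F(P):F]}+O(1)=2ml\bigl(d(P)+2[F:k(t)]\bigr)+O(1).\qquad∎
$$

Inseparable points need no exceptional set.

**Lemma 2.4.** *There is a constant $A>0$ such that $h_L(P)\le A\cdot d(P)+O(1)$ for all $P\in X(\bar F)\setminus X(F^s)$.*

*Proof.* Choose $m>0$ such that $\operatorname{Sym}^m\Omega^1_{X/F}\otimes L^{-1}$ is generated by global sections. For a suitable divisor $D$ on $C$, a basis of these sections extends to sections of $\operatorname{Sym}^m\Omega^1_{\mathcal X/C}\otimes\mathcal L^{-1}\otimes\mathcal O_C(D)$.

If $F(P)/F$ is inseparable, then $\Omega^1_{C_P/C}=\Omega^1_{C_P/k}$. The map $\iota_P^*\Omega^1_{\mathcal X/C}\to\Omega^1_{C_P/k}$ is non-zero, since the coordinates of $P$ generate $F(P)$ over $F$. So one of our sections gives a non-zero section of
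$$(\Omega^1_{C_P/k})^{\otimes m}\otimes\iota_P^*\mathcal L^{-1}\otimes\mathcal O_C(D).$$
Taking degrees, we get $h_L(P)\le m\cdot d(P)+\deg D$. ∎

## 3. Proofs of Theorem A and Theorem B

### 3.1. Proof of Theorem A

Take $Y$ as in Proposition 1.2, and put $\mathcal Y=Y\times\mathbb P^1$. Let $(t_0:t_1)$ be homogeneous coordinates on $\mathbb P^1$. By (1.2.1), the vector field
$$
\partial=t_0\frac{\partial}{\partial x_1}+t_1\frac{\partial}{\partial x_2}
$$
is well defined on $\mathcal Y$ up to local units. Its kernel is a coherent sheaf of $\mathcal O_{\mathcal Y}^p$-algebras containing the functions from $\mathbb P^1$. Let $\mathcal X$ be the spectrum of this sheaf. It is a projective variety, and we have morphisms
$$
\mathcal Y\xrightarrow{\ \rho\ }\mathcal X\xrightarrow{\ f\ }\mathbb P^1
$$
in which $\rho$ is a finite homeomorphism. The curves $\rho(\{y\}\times\mathbb P^1)$ for $y\in Y(k)$ are sections of $f$. This proves (3).

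By symmetry, it is enough to check the remaining properties over the chart $(t_0:t_1)=(1:t)$. Put
$$
y_1=x_1,\qquad y_2=x_2-tx_1,\qquad y_i=x_i\quad(i\ge3),\qquad u=y_1^p .
$$
Then $(y_1,\dots,y_n,t)$ are étale coordinates on $\mathcal Y$, and $\partial=\partial/\partial y_1$. The monomials in these coordinates with exponents less than $p$ form a basis of $\mathcal O_{\mathcal Y}$ over $\mathcal O_{\mathcal Y}^p$. Hence
$$\mathcal O_{\mathcal X}=\mathcal O_{\mathcal Y}^p[y_2,\dots,y_n,t].$$
It follows that $(u,y_2,\dots,y_n,t)$ are étale coordinates on $\mathcal X$. In particular, $f$ is smooth.

Consider the map $\rho^*\Omega^1_{\mathcal X/\mathbb P^1}\to\Omega^1_{\mathcal Y/\mathbb P^1}$ on a geometric fiber. Its image is spanned by $dy_2,\dots,dy_n$, so it is isomorphic to $\Lambda^{\oplus(n-1)}$. Its kernel is spanned by $du$. A change of coordinates gives
$$u'=(\alpha^p)^pu+(\beta_1^p)^p,\qquad \alpha^p,\ \beta_1^p\in\mathcal O_{\mathcal X}.$$
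Thus $du'=(\alpha^p)^p\,du$, and the kernel is $\Lambda^p$. We obtain an exact sequence
$$
0\to\Lambda^{p}\to\rho^*\Omega^1_{\mathcal X_t}\to\Lambda^{\oplus(n-1)}\to0.\tag{3.1.1}
$$
An extension of ample bundles is ample [Ha], and ampleness can be tested after a finite surjective pull-back. This proves (1).

Suppose that the Kodaira–Spencer map vanishes at $t=a\in k$. Then there is a $k$-derivation $\xi:\mathcal O_{\mathcal X}\to\mathcal O_{\mathcal X_a}$ with $\xi(t)=1$. Differentiation along the second factor of $Y\times\mathbb P^1$ gives a derivation $\eta:\mathcal O_{\mathcal X}\to\mathcal O_{Y\times\{a\}}$, also with $\eta(t)=1$. The difference $\rho^*\xi-\eta$ lies in $H^0(Y,\rho^*T_{\mathcal X_a})$, which is zero by Lemma 2.2 (1). Therefore
$$
\rho^*\xi(y_2)=\eta(y_2)=-x_1 .
$$
The left side is killed by $\partial$, while $\partial x_1=1$. This contradiction proves (2).

Let $X$ be the generic fiber, over $F=k(t)$. By (3), $X(F)$ is dense. Suppose that $X_{\bar F}\simeq X_0\otimes_k\bar F$. Since $H^0(X,T_X)=0$, the scheme of isomorphisms from $X_0\otimes_kF$ to $X$ is unramified over $F$. So an isomorphism exists over a finite separable extension of $F$. The Kodaira–Spencer map then vanishes generically, contrary to (2). ∎

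**Remark 3.1.2.** Let $\bar\mu_{\max}$ and $\bar\mu_{\min}$ be the Frobenius-stabilized extremal slopes of the cotangent bundle. In [GR], the lower bound on $p$ is used through the inequality $\bar\mu_{\max}<p\,\bar\mu_{\min}$. By (3.1.1), our fibers satisfy $\bar\mu_{\max}=p\,\bar\mu_{\min}$ for every polarization. So this strict inequality cannot be relaxed.

### 3.2. Proof of Theorem B

Every height is bounded above, up to $O(1)$, by a multiple of an ample height. We may therefore assume that $L$ is very ample. Put
$$\lambda(P)=\frac{h_L(P)}{d(P)+3}.$$
An inequality $h_L\le A\cdot d+O(1)$ with $A>0$ holds on a set if and only if $\lambda$ is bounded above on that set.

Call a closed subvariety $W\subset J_m$ *exceptional* if, for every non-empty open subset $W'\subset W$, the function $\lambda$ is unbounded above on $\{P\in X(F^s)\mid j_mP\in W'\}$. Noetherian induction gives the following.

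> **(3.2.1)** Every closed subset of $J_m$ contains finitely many exceptional subvarieties such that $\lambda$ is bounded above on the separable points whose jets lie in the rest of that subset.

Apply this to $J_0=X_{\bar F}$. The resulting finite union contains every exceptional subvariety of $X_{\bar F}$. By Lemma 2.4, $\lambda$ is bounded above at all algebraic points outside it. Hence Theorem B follows from the next proposition.

**Proposition 3.2.2.** *A closed subvariety $V\subset X_{\bar F}$ is exceptional if and only if it is of constant type.*

*Proof.* First assume that $V$ is exceptional. Then $\dim V>0$, and the separable points are dense in $V$. So $V$ comes from a variety $V^s$ over $F^s$.

We construct exceptional subvarieties $V_m\subset J_m$ with $V_0=V$ and with $V_m\to V_{m-1}$ finite and surjective. Suppose that $V_{m-1}$ is given, and apply (3.2.1) to its inverse image in $J_m$. Since $V_{m-1}$ is exceptional, one of the resulting subvarieties dominates it. Call this one $V_m$.

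The pull-back of $\Omega^1_{X/F}$ to $V_{m-1}$ is ample. If $V_m$ were not finite over $V_{m-1}$, Lemma 2.1 would give regular functions $g_1,\dots,g_l$ on $V_m$ forming a transcendence basis of its function field. Each affine coordinate of $V$ would be algebraic over $\bar F(g_1,\dots,g_l)$. So, for $j_mP$ in a dense open subset of $V_m$, we would have
$$
h_L(P)\le c\sum_i h(g_i(j_mP))+O(1)
$$
with a constant $c$. By Proposition 2.3, $\lambda$ would be bounded above there, a contradiction. Thus $V_m$ is finite over $V_{m-1}$. Moreover, $V_m\subset J_m(V^s)$, since jets of points of $V^s$ are dense in $V_m$.

Let $\psi_0:Y\to V$ be the cover given by Lemma 2.2 for $E=\Omega^1_{X/F}|_V$. We lift it to compatible morphisms $\psi_m:Y\to V_m$. Given $\psi_{m-1}$, let $Y'$ be a reduced irreducible component of $Y\times_{V_{m-1}}V_m$ dominating $Y$. The torsor $\psi_{m-1}^*J_m$ has a section over $Y'$, so it has a section $\psi_m$ over $Y$. Sections over $Y'$ are unique, so $\psi_m$ takes its values in $V_m$.

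By the definition of jets and the algebraization of formal morphisms [EGA, 5.4.1], the $\psi_m$ define a morphism
$$
\Psi:Y\otimes_{\bar F}\bar F[[s]]\to V^s\otimes_{F^s,\delta}\bar F[[s]]
$$
which reduces to $\psi_0$ modulo $s$. Both schemes are proper over a local ring, so $\Psi$ is finite. Its generic fiber is surjective for reasons of dimension.

It remains to replace $Y$ by a variety over $k$. Choose a finitely generated $k$-algebra $R\subset\bar F$ over which $Y$ has a projective model with geometrically integral fibers. The ring $R\otimes_kF^s$ is a domain, and $\delta(t)=t+s$ is transcendental over $\bar F$. A comparison of transcendence degrees shows that
$$
R\otimes_kF^s\to\bar F((s)),\qquad a\otimes b\mapsto a\,\delta(b),
$$
is injective.

The generic fiber of $\Psi$ spreads out to a finite surjective morphism over a finitely generated $(R\otimes_kF^s)$-subalgebra $R'\subset\bar F((s))$. The image of $\operatorname{Spec}R'$ contains a dense open subset of $\operatorname{Spec}(R\otimes_kF^s)$. It therefore contains a point coming from a $k$-point of $\operatorname{Spec}R$. Specializing at an $\bar F$-point of $\operatorname{Spec}R'$ above it gives a finite surjective morphism $Y_0\otimes_k\bar F\to V$. Hence $V$ is of constant type.

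Conversely, let $\psi:Y_0\otimes_k\bar F\to V$ be finite and surjective, with $\dim V>0$. It is defined over a finite extension $F_1$ of $F$. Let $V'\subset V$ be a non-empty open subset. Choose a point of $Y_0(k)$ which maps into $V'$, and let $B$ be the normalization of a curve in $Y_0$ through that point. All but finitely many points of $B(\bar F)$ map into $V'$.

Choose non-constant elements $g\in k(B)$ and $a\in F_1$. For each $i$, embed $k(B)^{1/p^i}$ in $\bar F$ over $k$ so that $g^{1/p^i}\mapsto a$. Restricting to $k(B)$ gives a point $b_i\in B(\bar F)$ with $g(b_i)=a^{p^i}$. Let $P_i$ be its image in $V$. The pull-back of $L$ to $B_{\bar F}$ is ample, so $h_L(P_i)\to\infty$. In particular, $P_i\in V'$ for large $i$.

The field $k(B)^{1/p^i}$ has genus $g(B)$ and degree $\deg g$ over $k(a)$. By Castelnuovo's inequality, its compositum with $F_1$ has bounded genus. This compositum contains $F(P_i)$, so $d(P_i)$ is bounded. Thus $\lambda(P_i)\to\infty$. By Lemma 2.4, almost all the $P_i$ are separable. Therefore $V$ is exceptional. ∎

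## References

[BS] A. Blum and U. Stuhler, *Drinfeld modules and elliptic sheaves*, in: Vector bundles on curves — new directions, Lecture Notes in Math. 1649, Springer, 1997.

[Dr] V. G. Drinfeld, *Elliptic modules*, Math. USSR-Sb. 23 (1974).

[EGA] A. Grothendieck, *Éléments de géométrie algébrique III*, première partie, Publ. Math. IHÉS 11 (1961).

[Ga] C. Gasbarri, *On some differences between number fields and function fields*, arXiv:1606.06517.

[GR] H. Gillet and D. Rössler, *Rational points of varieties with ample cotangent bundle over function fields*, Math. Ann. 371 (2018); arXiv:1312.6008.

[Gr] H. Grauert, *Mordells Vermutung über rationale Punkte auf algebraischen Kurven und Funktionenkörper*, Publ. Math. IHÉS 25 (1965).

[Ha] R. Hartshorne, *Ample vector bundles*, Publ. Math. IHÉS 29 (1966).

[KM] N. Katz and B. Mazur, *Arithmetic moduli of elliptic curves*, Ann. of Math. Studies 108, Princeton, 1985.

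[Ki] M. Kim, *Geometric height inequalities and the Kodaira–Spencer map*, Compositio Math. 105 (1997).

[LRS] G. Laumon, M. Rapoport and U. Stuhler, *$\mathcal D$-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).

[Ma] Yu. I. Manin, *Rational points on algebraic curves over function fields*, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

[Mt] E. Mantovan, *A compactification of Igusa varieties*, Math. Ann. 340 (2008).

[MD] M. Martin-Deschamps, *Propriétés de descente des variétés à fibré cotangent ample*, Ann. Inst. Fourier 34 (1984).

[MB] L. Moret-Bailly, *Familles de courbes et de variétés abéliennes sur $\mathbb P^1$, II*, Astérisque 86 (1981).

[Mo] A. Moriwaki, *Geometric height inequality on varieties with ample cotangent bundles*, arXiv:alg-geom/9311003.

[Mu] G. A. Mustafin, *Nonarchimedean uniformization*, Math. USSR-Sb. 34 (1978).

[No] J. Noguchi, *A higher dimensional analogue of Mordell's conjecture over function fields*, Math. Ann. 258 (1981).

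[Sa] P. Samuel, *Compléments à un article de Hans Grauert sur la conjecture de Mordell*, Publ. Math. IHÉS 29 (1966).

[Sz] L. Szpiro, *Propriétés numériques du faisceau dualisant relatif*, Astérisque 86 (1981).
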